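\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem~\ref{t:cat}}
\newtheorem*{theoremB}{Theorem~\ref{t:lower}}
\newtheorem*{theoremC}{Theorem~\ref{t:minors}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bT}{\mathbf{T}}
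\newcommand{\cX}{\widehat{X}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tdeg}{tdeg}
\DeclareMathOperator{\mdeg}{mdeg}
\DeclareMathOperator{\ddeg}{ddeg}

\begin{document}

\title[Exact Degrees in Hilbert's 17th Problem]
  {Exact Quadratic Degree Bounds in Hilbert's 17th Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We introduce a parity obstruction, built from secant varieties, to writing a
  form as a sum of squares of rational functions of small degree. For every
  positive integer $r$, we exhibit an explicit nonnegative form of degree $2r$
  in $4r-1$ variables whose smallest denominator and smallest sum-of-squares
  multiplier both have degree exactly $r(r-1)$. The same value is exact for the
  Study determinant of a generic quaternionic $(r\times r)$-matrix and for all
  odd powers of these forms.
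\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Overview}

\noindent
Artin \cite{Artin} solved Hilbert's 17th problem by showing that every
nonnegative real polynomial $f$ is a sum of squares of rational functions.
Equivalently, there is a nonzero sum of squares $g$ such that $fg$ is a sum of
squares. The degree of the multiplier $g$ controls the cost of finding this
certificate, and it is hard to prove that it must be large. The published lower
bounds known to us grow linearly, either with the number of variables or with
the degree of $f$.

One way to produce multipliers goes back to Hilbert's work on ternary forms
\cite{Hilbert}. He finds a nonnegative form $g_1$ of smaller degree such that
$fg_1$ is a sum of squares, then a form $g_2$ that does the same for $g_1$, and
so on. Blekherman, Sinn, Smith, and Velasco \cite{BSSV} call each step a
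\emph{transfer} and extend the method to real algebraic surfaces. The
sum-of-squares multiplier obtained at the end is the product $g_1g_2\dotsb$, so
its degree is quadratic in the degree of $f$ although every step has linear
degree. It is natural to ask whether this quadratic growth is ever necessary.

We show that it is, once the number of variables may grow linearly with the
degree. Our examples are real forms of two classical invariants, the
catalecticant of a binary form and the determinant. Each admits a chain of
transfers like Hilbert's. We prove that the multiplier produced by this chain
has the smallest possible degree among all certificates. This determines the
exact degree in Hilbert's 17th problem for an infinite family of forms.

The lower bound comes from evaluating polynomials at sums of conjugate pairs of
complex points on a real variety. Scaling the pairs independently attaches a
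partition to every polynomial. Over the real numbers, the two points in a pair
are tied together, and this prevents cancellation in a sum of squares. Over the
complex numbers, all of the points can be permuted, and this prevents the
partition from repeating an odd part. A certificate for one of our forms would
yield two such partitions whose first $r$ parts differ by $1$. These parts must
then be distinct, which forces their sum to be quadratic in $r$.

\subsection*{Main results}

We measure certificates for a nonzero nonnegative polynomial $f$ in three ways.
\begin{itemize}
\item The \emph{transfer degree} $\tdeg(f)$ is the least degree of a nonzero
  polynomial $g$ such that $fg$ is a sum of squares.
\item The \emph{multiplier degree} $\mdeg(f)$ is the least degree of a nonzero
  sum of squares $g$ such that $fg$ is a sum of squares.
\item The \emph{denominator degree} $\ddeg(f)$ is the least integer $e$ such
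  that $f=\sum_j (p_j/q_j)^2$ for some polynomials $p_j$ and $q_j$ with
  $\deg q_j\leqslant e$ for all $j$.
\end{itemize}
The number of squares is unrestricted, the polynomials need not be homogeneous,
and the denominators $q_j$ need not be equal.

Fix a positive integer $r$. Let $c_0$ be a real variable, let
$c_1,c_2,\dotsc,c_{2r-1}$ be complex variables, and set
$c_{-j}:=(-1)^j\,\overline{c_j}$. We regard the Toeplitz determinant
\[
  f_r := \det\bigl[c_{j-i}\bigr]_{1\leqslant i,j\leqslant 2r}
\]
as a form of degree $2r$ in $4r-1$ real variables. Up to sign, it is the
catalecticant of a binary form of degree $4r-2$, with the real structure induced
by the antipodal map on the Riemann sphere. Our principal result computes all
three invariants of $f_r$.

\begin{theoremA}
  The form $f_r$ has real coefficients and is nonnegative. For any odd positive
  integer $k$, we have
  \[
    \mdeg(f_r^k)=\ddeg(f_r^k)=r(r-1)
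    \qquad\text{and}\qquad \tdeg(f_r^k)=2r-2 \, .
  \]
  Moreover, $f_r^k$ is a sum of four squares of rational functions having a
  common denominator of degree $r(r-1)$.
\end{theoremA}

\noindent
In terms of the number $n=4r-1$ of variables, the optimal degree is
$(n+1)(n-3)/16$. For instance, $f_{10}$ is a form of degree $20$ in $39$
variables that requires a multiplier of degree $90$. The lower bound on the
multiplier degree persists on an open set of positive definite forms; see
Corollary~\ref{c:open}.

The lower bounds are a special case of a general theorem on equations of secant
varieties. The variety in its statement need not have any real points.

\begin{theoremB}
  Assume that $X$ is a nondegenerate geometrically-integral real projective
  variety. Let $f$ be a nonzero nonnegative form of degree $2r$ that vanishes on
  the span of any $2r-1$ complex points of $X$. For any odd positive integer
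  $k$, we have
  \[
    \tdeg(f^k)\geqslant 2r-2\,,\qquad \mdeg(f^k)\geqslant r(r-1)\,,
    \qquad \ddeg(f^k)\geqslant r(r-1)\,.
  \]
\end{theoremB}

The matching upper bounds use a chain of principal minors
$1=\Delta_0,\Delta_1,\dotsc,\Delta_r=f_r$ with $\deg\Delta_j=2j$, described in
Section~\ref{s:cat}. Among the products of these minors, the parity obstruction
identifies exactly which ones are sums of squares.

\begin{theoremC}
  Let $a_1,a_2,\dotsc,a_r$ be nonnegative integers and set
  $b_i:=a_i+a_{i+1}+\dotsb+a_r$. The product
  $\Delta_1^{a_1}\Delta_2^{a_2}\dotsb\Delta_r^{a_r}$ is a sum of squares if and
  only if no odd integer occurs twice in the sequence $b_1,b_2,\dotsc,b_r$.
\end{theoremC}

These results fall short of determining the worst case in Hilbert's 17th
problem. In our examples the degree and the number of variables grow together.
We do not decide whether forms of a fixed degree in $n$ variables always have
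multipliers of degree polynomial in $n$, and we do not determine the optimal
degree for ternary forms.

\subsection*{Relationship with earlier work}

Lombardi, Perrucci, and Roy \cite{LPR} bound the degrees in Artin's theorem by a
tower of five exponentials. In the other direction, Blekherman, Gouveia, and
Pfeiffer \cite{BGP} use the hypercube to construct quartics whose multiplier
degree grows at least linearly with the number of variables. Blekherman, Smith,
and Velasco \cite{BSV} prove sharp bounds on real curves, and they deduce lower
bounds for ternary forms that are linear in the degree. Particular small cases
are treated in \cite{GKZ}, \cite{BSSV}, and \cite{CP}. The exponential lower
bound of Grigoriev and Vorobjov \cite{GV} concerns Positivstellensatz
refutations of infeasible systems and does not apply to multipliers.

For $r=2$, the Study determinant measures the defect in the quaternionic
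Cauchy--Schwarz inequality, and it is known not to be a sum of squares; see
\cite{GT} and \cite[\S6.2]{NS}. Forms with no odd power equal to a sum of
squares are studied in \cite{BKR}. For the forms $f_r$, passing to an odd power
does not even lower the multiplier degree.

Several of our ingredients are classical. The absence of cancellation among the
extreme terms in a sum of squares underlies the Newton polytope method of
Reznick \cite{Reznick}. The multilinearity of the lowest-degree equations of a
secant variety is a basic fact about prolongations; see \cite{SS}. Our
partitions resemble the shapes that De Concini, Eisenbud, and Procesi \cite{DEP}
use to measure vanishing along determinantal varieties. The upper bound combines
Jacobi's identity and standard properties of quaternionic determinants
\cite{Aslaksen} with Hilbert's descent, in the form given in \cite[\S4]{BSSV}.
To our knowledge, the parity constraint in Lemma~\ref{l:parity} and its use to
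bound multipliers are new.

\subsection*{Structure of the paper}

In Section~\ref{s:weights}, we attach a weight to every real polynomial and
establish the parity constraint. Section~\ref{s:lower} computes the weight of a
secant equation and proves Theorem~\ref{t:lower}. In Section~\ref{s:study}, we
construct certificates for quaternionic determinants and give a criterion for
them to be optimal. Section~\ref{s:cat} applies this criterion to
catalecticants.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weights of Polynomials}
\label{s:weights}

\noindent
This section uses a real projective variety to attach a partition to each
nonzero real polynomial; see Definition~\ref{d:weight}. We show that this
partition is compatible with sums of squares and never repeats an odd part.

Fix a real vector space $V$ of positive dimension $n$ and let
$S:=\operatorname{Sym}(V^*)$ be its ring of polynomial functions. Write
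$v\mapsto\overline{v}$ for the conjugation on $V_{\CC}:=V\otimes_{\RR}\CC$ whose
fixed locus is $V$. Let $X$ be a nondegenerate geometrically-integral real
subvariety of $\PP(V)$ and let $\cX\subseteq V_{\CC}$ be the affine cone over
its complex points. Concretely, $\cX$ is an irreducible complex variety that
spans $V_{\CC}$ and is stable under both conjugation and multiplication by
complex scalars.

Let $B$ be the ring of regular functions on the product $\cX^{2n}$. This product
is irreducible, so $B$ is a domain. Scaling the factors separately makes $B$ an
$\NN^{2n}$-graded ring. Consider the ring homomorphism $\Phi\colon S\to B$
defined by
\[
  \Phi(p)(v_1,v_2,\dotsc,v_{2n}) := p(v_1+v_2+\dotsb+v_{2n}) \, .
\]
Every vector in $V_{\CC}$ is a sum of $n$ points of $\cX$, so $\Phi$ is
injective. The \emph{support} of a polynomial $p$ is the set of multidegrees
$\lambda\in\NN^{2n}$ in which $\Phi(p)$ has a nonzero component. Since $\Phi(p)$
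is a symmetric function of $v_1,v_2,\dotsc,v_{2n}$, the support is stable under
all permutations of the $2n$ coordinates.

We now group the factors in pairs. Define $\pi\colon\NN^{2n}\to\NN^n$ by
\[
  \pi(\lambda):=(\lambda_1+\lambda_2,\ \lambda_3+\lambda_4,\ \dotsc,\
  \lambda_{2n-1}+\lambda_{2n})\,.
\]
This map induces a coarser $\NN^n$-grading on $B$. For any $m\in\NN^n$, write
$p_m$ for the component of $\Phi(p)$ having coarse degree $m$ and set
$|m|:=m_1+m_2+\dotsb+m_n$. We order $\NN^n$ lexicographically.

\begin{definition}
  \label{d:weight}
  The \emph{weight} $\wt(p)$ of a nonzero polynomial $p$ in $S$ is the largest
  $m\in\NN^n$ such that $p_m\neq0$. Equivalently, it is the largest value of
  $\pi$ on the support of $p$. The \emph{initial form} of $p$ is the element
  $\ini(p):=p_{\wt(p)}$ in $B$.
\end{definition}

To bring in the real structure, consider the set of conjugate pairs
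\[
  Z:=\bigl\{(u_1,\overline{u_1},u_2,\overline{u_2},\dotsc,u_n,\overline{u_n})
  \bigm| u_1,u_2,\dotsc,u_n\in\cX\bigr\}\subseteq\cX^{2n}\,.
\]

\begin{lemma}
  \label{l:dense}
  An element of $B$ that vanishes on $Z$ is zero.
\end{lemma}

\begin{proof}
  Set $Y:=\cX^n$. After reordering the factors, we are given a regular function
  $F$ on $Y\times Y$ such that $F(y,\overline{y})=0$ for all $y$ in $Y$. Choose
  a biholomorphism $\varphi$ from a ball $U$, centred at the origin of
  $\CC^{\dim Y}$, onto a Euclidean open subset of the nonsingular locus of $Y$.
  The function
  \[
    G(z,w):=F\bigl(\varphi(z),\overline{\varphi(\overline{w})}\bigr)
  \]
  is holomorphic on $U\times U$ and satisfies $G(z,\overline{z})=0$. Applying
  the operators $\partial_z^{\alpha}\,\partial_{\overline{z}}^{\beta}$ to this
  identity at the origin shows that every Taylor coefficient of $G$ is zero.
  Hence, $F$ vanishes on $\varphi(U)\times\overline{\varphi(U)}$. This set is
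  Zariski dense in the irreducible variety $Y\times Y$, so $F=0$.
\end{proof}

The next proposition collects the formal properties of weights.

\begin{proposition}
  \label{p:weights}
  Let $p,q,p_1,p_2,\dotsc,p_s$ be nonzero polynomials in $S$.
  \begin{enumerate}
  \item We have $\wt(pq)=\wt(p)+\wt(q)$ and $|\wt(p)|\leqslant\deg p$.
  \item We have $\wt(p_1^2+p_2^2+\dotsb+p_s^2)=2\max_j\wt(p_j)$.
  \item If $p$ does not change sign on $V$, then every entry of $\wt(p)$ is
    even.
  \end{enumerate}
\end{proposition}

\begin{proof}
  The equality in part~(i) holds because $B$ is a domain and the lexicographic
  order is compatible with addition. The inequality holds because the entries of
  any multidegree in the support of $p$ add up to at most $\deg p$.

  For any point $z=(u_1,\overline{u_1},\dotsc,u_n,\overline{u_n})$ in $Z$ and
  any $t$ in $\RR^n$, we have
  \begin{equation}
    \label{e:scale}
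    p\bigl(t_1(u_1+\overline{u_1})+\dotsb+t_n(u_n+\overline{u_n})\bigr)
    =\sum_{m\in\NN^n}p_m(z)\,t_1^{m_1}t_2^{m_2}\dotsb t_n^{m_n}\,.
  \end{equation}
  The left side is real, because $p$ is evaluated at a point of $V$. It follows
  that every coefficient $p_m(z)$ is real. In particular, initial forms are
  real-valued on $Z$.

  For part~(ii), set $m:=\max_j\wt(p_j)$. The image of $\sum_j p_j^2$ under
  $\Phi$ has no component of coarse degree greater than $2m$. Its component of
  degree $2m$ is the sum of the squares $\ini(p_j)^2$ over those $j$ with
  $\wt(p_j)=m$. Each of these squares is nonnegative on $Z$ and, by
  Lemma~\ref{l:dense}, is positive at some point of $Z$. Thus, their sum is
  nonzero.

  For part~(iii), we may assume that $p$ is nonnegative. By
  Lemma~\ref{l:dense}, there is a point $z$ in $Z$ at which $\ini(p)$ does not
  vanish. For this point, \eqref{e:scale} is a nonnegative polynomial on $\RR^n$
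  whose lexicographically largest exponent is $\wt(p)$. A nonzero nonnegative
  polynomial has even degree in $t_1$, and its leading coefficient with respect
  to $t_1$ is a nonnegative polynomial in $t_2,t_3,\dotsc,t_n$. By induction on
  the number of variables, all entries of its largest exponent are even.
\end{proof}

So far, we have only used the points in conjugate pairs. The key constraint
comes from the permutations that break up these pairs.

\begin{definition}
  A vector $m\in\NN^n$ is \emph{admissible} if
  $m_1\geqslant m_2\geqslant\dotsb\geqslant m_n$ and no odd integer occurs twice
  among its entries.
\end{definition}

\begin{lemma}
  \label{l:parity}
  The weight of every nonzero polynomial in $S$ is admissible.
\end{lemma}

\begin{proof}
  Set $m:=\wt(p)$ and choose $\lambda$ in the support of $p$ with
  $\pi(\lambda)=m$. Fix an index $1\leqslant i<n$. Let
  $\alpha\geqslant\beta\geqslant\gamma\geqslant\delta$ be the four numbers
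  $\lambda_{2i-1},\lambda_{2i},\lambda_{2i+1},\lambda_{2i+2}$ in decreasing
  order, and let $\lambda'$ be obtained from $\lambda$ by sorting these four
  entries. By symmetry, $\lambda'$ also lies in the support of $p$.

  The first $i-1$ entries of $\pi(\lambda')$ agree with those of $m$, so the
  maximality of $m$ gives $\alpha+\beta\leqslant m_i$. On the other hand, $m_i$
  is the sum of two of the four numbers, so $m_i\leqslant\alpha+\beta$. We
  deduce that $m_i=\alpha+\beta$ and $m_{i+1}=\gamma+\delta$, whence
  $m_i\geqslant m_{i+1}$. If equality holds, then
  $\alpha=\beta=\gamma=\delta$ and $m_i=2\alpha$ is even.
\end{proof}

Combining this lemma with Proposition~\ref{p:weights}~(ii) produces the
obstruction.

\begin{corollary}
  \label{c:sos}
  The weight of a nonzero sum of squares in $S$ is twice an admissible vector.
  \qed
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
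\section{Bounds for Secant Equations}
\label{s:lower}

\noindent
This section proves the general lower bound. We keep the notation from
Section~\ref{s:weights}. For any $0\leqslant j\leqslant n$, let
$\omega_j\in\NN^n$ be the vector whose first $j$ entries are $1$ and whose other
entries are $0$. We start by computing the weight of a secant equation.

\begin{lemma}
  \label{l:secant}
  Let $r$ be a positive integer and let $f\in S$ be a nonzero form of degree
  $2r$ that vanishes at every sum of $2r-1$ points of $\cX$. We have
  $r\leqslant n$ and $\wt(f)=2\omega_r$.
\end{lemma}

\begin{proof}
  Let $I$ be a subset of $\{1,2,\dotsc,2n\}$ with at most $2r-1$ elements.
  Setting $v_i=0$ for all $i\notin I$ annihilates the components of $\Phi(f)$
  whose multidegree has a nonzero entry outside $I$, and it leaves the other
  components unchanged. By hypothesis, the result of this substitution is zero.
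  Hence, every $\lambda$ in the support of $f$ has at least $2r$ nonzero
  entries. These entries add up to $2r$, so $\lambda$ has exactly $2r$ nonzero
  entries and each equals $1$. The support is nonempty and stable under
  permutations, so $r\leqslant n$ and the support consists of all such vectors.
  The largest value of $\pi$ on them is $2\omega_r$.
\end{proof}

To treat denominators, we use the sign-changing criterion
\cite[Theorem~4.5.1]{BCR}: if an irreducible polynomial $h$ in $S$ changes sign
on $V$, then $h$ divides every polynomial that vanishes on the real zeros of
$h$. It has the following standard consequence.

\begin{lemma}
  \label{l:den}
  Suppose that a polynomial $F$ in $S$ equals $\sum_j(p_j/q_j)^2$, where $p_j$
  and $q_j$ are coprime nonzero polynomials for each $j$. None of the
  denominators $q_j$ changes sign on $V$.
\end{lemma}

\begin{proof}
  The inequality $p_j^2\leqslant F\,q_j^2$ holds wherever all of the
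  denominators are nonzero, so it holds on $V$ by continuity. Thus, $p_j$
  vanishes on the real zeros of $q_j$. If $q_j$ changed sign, then one of its
  irreducible factors would change sign. That factor would divide $p_j$,
  contradicting coprimality.
\end{proof}

\begin{theorem}
  \label{t:lower}
  Assume that $X$ is a nondegenerate geometrically-integral real projective
  variety. Let $f$ be a nonzero nonnegative form of degree $2r$ that vanishes on
  the span of any $2r-1$ complex points of $X$. For any odd positive integer
  $k$, we have
  \[
    \tdeg(f^k)\geqslant 2r-2\,,\qquad \mdeg(f^k)\geqslant r(r-1)\,,
    \qquad \ddeg(f^k)\geqslant r(r-1)\,.
  \]
\end{theorem}

\begin{proof}
  Lemma~\ref{l:secant} and Proposition~\ref{p:weights}~(i) give
  $\wt(f^k)=2k\,\omega_r$.

  Suppose that $g$ is nonzero and $f^kg$ is a sum of squares. By
  Corollary~\ref{c:sos}, there is an admissible vector $m$ such that
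  $\wt(g)+2k\,\omega_r=2m$. For any $1\leqslant i<r$, we have
  $m_i\geqslant m_{i+1}\geqslant k$. The odd integer $k$ cannot occur twice in
  $m$, so $m_i\geqslant k+1$. Thus, the first $r-1$ entries of $\wt(g)$ are at
  least $2$, and $\deg g\geqslant|\wt(g)|\geqslant 2r-2$.

  The other two bounds rest on the following observation:
  \begin{equation}
    \label{e:stair}
    \text{if both $m$ and $m+k\,\omega_r$ are admissible, then }
    m_1>m_2>\dotsb>m_r\,.
  \end{equation}
  Indeed, an equality $m_i=m_{i+1}$ with $i<r$ would force both $m_i$ and
  $m_i+k$ to be even.

  Suppose that $g$ and $f^kg$ are both nonzero sums of squares. Applying
  Corollary~\ref{c:sos} to each of them, we see that $\wt(g)=2m$ where both $m$
  and $m+k\,\omega_r$ are admissible. By \eqref{e:stair}, we have
  $m_i\geqslant r-i$ for all $1\leqslant i\leqslant r$. It follows that
  \[
    \deg g\geqslant 2|m|\geqslant 2\sum_{i=1}^{r}(r-i)=r(r-1)\,.
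  \]

  Finally, suppose that $f^k=\sum_j(p_j/q_j)^2$. Discarding the zero terms and
  cancelling common factors does not increase the degrees of the denominators,
  so we may assume that Lemma~\ref{l:den} applies. Let $q$ be the product of all
  the $q_j$. Applying Proposition~\ref{p:weights}~(i) and (ii) to the identity
  \[
    f^kq^2=\sum_j\bigl(p_j\cdot(q/q_j)\bigr)^2
  \]
  yields an index $j$ such that $\wt(p_j)=\wt(q_j)+k\,\omega_r$. Set
  $m:=\wt(q_j)$. Lemma~\ref{l:parity} and \eqref{e:stair} show that
  $m_1>m_2>\dotsb>m_r$. Lemma~\ref{l:den} and
  Proposition~\ref{p:weights}~(iii) show that these entries are even. Therefore,
  we have $m_i\geqslant 2(r-i)$ for all $1\leqslant i\leqslant r$, and
  $\deg q_j\geqslant|m|\geqslant r(r-1)$.
\end{proof}

The bound on multipliers also constrains every chain of transfers, whatever its
length.

\begin{corollary}
  \label{c:chain}
  Let $f$ be as in Theorem~\ref{t:lower}. Suppose that $g_0,g_1,\dotsc,g_t$ are
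  nonzero polynomials such that $g_0=f$, the product $g_{i-1}g_i$ is a sum of
  squares for all $1\leqslant i\leqslant t$, and $g_t$ is a sum of squares. We
  have $\deg g_1+\deg g_2+\dotsb+\deg g_t\geqslant r(r-1)$.
\end{corollary}

\begin{proof}
  In each of the products $g_1g_2\dotsb g_t$ and $g_0g_1\dotsb g_t$, pair
  consecutive factors starting from the left. Only $g_t$ can be left over, so
  both products are sums of squares. Hence, the first has degree at least
  $\mdeg(f)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to Quaternionic Determinants}
\label{s:study}

\noindent
We now construct certificates that attain the bounds in Theorem~\ref{t:lower}.
For an element of $S_{\CC}:=S\otimes_{\RR}\CC$, a bar denotes conjugation of its
coefficients. A $(2r\times2r)$-matrix $\bM$ over $S_{\CC}$ is
\emph{quaternionic} if it is an $(r\times r)$-array of blocks of the form
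\[
  \begin{bmatrix} a & b\\ -\overline{b} & \overline{a}\end{bmatrix}\,.
\]
Equivalently, it satisfies $\overline{\bM}=\bJ^{-1}\bM\,\bJ$, where $\bJ$ is the
block-diagonal matrix with $r$ blocks
$\bigl[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr]$. This equation shows
that $\det\bM$ has real coefficients. It also shows that products, adjugates,
and inverses of quaternionic matrices are quaternionic. The polynomial $\det\bM$
is the \emph{Study determinant} of the corresponding $(r\times r)$-matrix of
quaternions; see \cite{Aslaksen}.

For any $1\leqslant j\leqslant r$, let $\Delta_j\in S$ be the leading principal
minor of $\bM$ of size $2j$, and set $\Delta_0:=1$. Consecutive minors are
related by a transfer.

\begin{lemma}
  \label{l:jacobi}
  For any quaternionic matrix $\bM$ and any $1\leqslant j\leqslant r$, the
  product $\Delta_{j-1}\Delta_j$ is a sum of four squares in $S$, and $\Delta_j$
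  is nonnegative.
\end{lemma}

\begin{proof}
  Let $\bM_j$ be the leading principal submatrix of size $2j$. Jacobi's identity
  for the minors of an adjugate states that the lower right $(2\times2)$-block
  of $\adj(\bM_j)$ has determinant $\Delta_{j-1}\Delta_j$. Since $\adj(\bM_j)$
  is quaternionic, this determinant equals $a\overline{a}+b\overline{b}$ for
  some $a$ and $b$ in $S_{\CC}$. Taking the real and imaginary parts of $a$ and
  $b$ gives the four squares.

  It suffices to prove nonnegativity for the generic quaternionic matrix,
  because every other one is a specialization of it. For the generic matrix,
  none of the polynomials $\Delta_j$ is zero. If $\Delta_{j-1}$ is nonnegative,
  then it is positive on a dense set, and the first part shows that $\Delta_j$
  is nonnegative on this set. The claim follows by continuity and induction.
\end{proof}

Multiplying these transfers together gives the upper bounds.

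\begin{proposition}
  \label{p:upper}
  Let $\bM$ be a quaternionic $(2r\times2r)$-matrix of linear forms such that
  $f:=\det\bM$ is nonzero. For any odd positive integer $k$, we have
  $\tdeg(f^k)\leqslant2r-2$ and $\mdeg(f^k)\leqslant r(r-1)$. Moreover, $f^k$ is
  a sum of four squares of rational functions having a common denominator of
  degree $r(r-1)$.
\end{proposition}

\begin{proof}
  Since $f^{k-1}$ is a square, we may assume that $k=1$. Choose a point $x$ in
  $V$ with $f(x)\neq0$. Replacing $\bM$ by the quaternionic matrix
  $\bM(x)^{-1}\bM$ divides $f$ by the positive number $f(x)$, so we may assume
  that $\bM(x)$ is the identity matrix. Each $\Delta_j$ is then a nonzero form
  of degree $2j$. Lemma~\ref{l:jacobi} shows that $f\Delta_{r-1}$ is a sum of
  squares, so $\tdeg(f)\leqslant 2r-2$.

  Set $P_j:=\Delta_0\Delta_1\dotsb\Delta_j$. We have $P_0=1$,
  $P_1=\Delta_0\Delta_1$, and $P_j=P_{j-2}\cdot(\Delta_{j-1}\Delta_j)$ for all
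  $2\leqslant j\leqslant r$. Lemma~\ref{l:jacobi} and Euler's four-square
  identity imply that every $P_j$ is a sum of four squares. The form
  $g:=P_{r-1}$ has degree $2+4+\dotsb+(2r-2)=r(r-1)$ and satisfies $fg=P_r$, so
  $\mdeg(f)\leqslant r(r-1)$. Lastly, we have $f=P_{r-1}P_r/g^2$, and the
  numerator is again a sum of four squares.
\end{proof}

The upper and lower bounds meet when the matrix has rank one along a
nondegenerate variety.

\begin{theorem}
  \label{t:exact}
  Let $\bM$ be a quaternionic $(2r\times2r)$-matrix of linear forms on $V$ such
  that $f:=\det\bM$ is nonzero. Assume that $\bM$ has rank at most $1$ at every
  complex point of a nondegenerate geometrically-integral real subvariety $X$ of
  $\PP(V)$. The form $f$ is nonnegative and, for any odd positive integer $k$,
  we have $\mdeg(f^k)=\ddeg(f^k)=r(r-1)$ and $\tdeg(f^k)=2r-2$.
\end{theorem}

\begin{proof}
  Lemma~\ref{l:jacobi} shows that $f$ is nonnegative. The entries of $\bM$ are
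  linear, so $\bM$ has rank at most $2r-1$ at any sum of $2r-1$ points of $\cX$.
  Hence, $f$ vanishes at all such sums. Theorem~\ref{t:lower} gives the lower
  bounds and Proposition~\ref{p:upper} gives the upper bounds.
\end{proof}

\begin{example}[The generic Study determinant]
  \label{e:study}
  Let $V$ be the real vector space of quaternionic $(2r\times2r)$-matrices with
  entries in $\CC$, which has dimension $4r^2$. Its complexification is the
  space of all complex $(2r\times2r)$-matrices, with the conjugation
  $\mathbf{A}\mapsto\bJ\,\overline{\mathbf{A}}\,\bJ^{-1}$. The matrices of rank
  at most $1$ form an irreducible cone that spans this space and is stable under
  the conjugation. Theorem~\ref{t:exact} shows that the Study determinant of a
  generic $(r\times r)$-matrix of quaternions has multiplier degree and
  denominator degree exactly $r(r-1)$.
\end{example}

\begin{remark}
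  In the setting of Theorem~\ref{t:exact}, the $r$ identities from
  Lemma~\ref{l:jacobi} each have degree at most $4r-2$, and together they
  certify that $f$ is nonnegative. By contrast, a single identity $fg=s$ with
  nonzero sums of squares $g$ and $s$ has degree at least $r(r+1)$. Thus, the
  accumulation of degrees that occurs when a chain of transfers is merged into
  one certificate, as in \cite[\S4]{BSSV}, cannot be avoided in general.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to Catalecticants}
\label{s:cat}

\noindent
The forms in Example~\ref{e:study} have $4r^2$ variables. By taking $X$ to be a
curve, we obtain the same degrees with only $4r-1$ variables.

Set $\ell:=2r-1$. Index the coordinates on $\CC^{2\ell+1}$ as
$c_{-\ell},\dotsc,c_{\ell}$ and consider the antilinear involution $\tau$
defined by $(\tau c)_j:=(-1)^j\,\overline{c_{-j}}$. Let $V$ be its fixed locus.
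This is a real vector space of dimension $4r-1$, with coordinates given by $c_0$
and the real and imaginary parts of $c_1,c_2,\dotsc,c_\ell$. Its
complexification is $\CC^{2\ell+1}$ with the conjugation $\tau$. The form $f_r$
is the determinant of the matrix of linear forms
$\bT:=[c_{j-i}]_{1\leqslant i,j\leqslant 2r}$.

\begin{theorem}
  \label{t:cat}
  The form $f_r$ has real coefficients and is nonnegative. For any odd positive
  integer $k$, we have
  \[
    \mdeg(f_r^k)=\ddeg(f_r^k)=r(r-1)
    \qquad\text{and}\qquad \tdeg(f_r^k)=2r-2 \, .
  \]
  Moreover, $f_r^k$ is a sum of four squares of rational functions having a
  common denominator of degree $r(r-1)$.
\end{theorem}

\begin{proof}
  It suffices to verify the hypotheses of Theorem~\ref{t:exact}; the last
  assertion then follows from Proposition~\ref{p:upper}.

  We first rearrange $\bT$ into a quaternionic matrix. For any index
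  $1\leqslant i\leqslant2r$, set $i':=2r+1-i$, so that $i$ and $i'$ have
  opposite parity. On $V$, we have
  \[
    \bT_{i',j'}=c_{i-j}=(-1)^{i+j}\,\overline{\bT_{i,j}}\,.
  \]
  When $i$ and $j$ are both odd, it follows that
  \[
    \begin{bmatrix}\bT_{i,j}&\bT_{i,j'}\\ \bT_{i',j}&\bT_{i',j'}\end{bmatrix}
    =\begin{bmatrix}\bT_{i,j}&\bT_{i,j'}\\[2pt]
      -\overline{\bT_{i,j'}}&\overline{\bT_{i,j}}\end{bmatrix}\,.
  \]
  Hence, listing both the rows and the columns of $\bT$ in the order
  $1,1',3,3',\dotsc,\ell,\ell'$ produces a quaternionic matrix $\bM$ with
  $\det\bM=f_r$. At the point of $V$ where $c_0=1$ and all other coordinates
  vanish, $\bM$ is the identity matrix, so $f_r\neq0$.

  Next, let $\cX$ be the cone over the rational normal curve of degree $2\ell$.
  It consists of the vectors
  \[
    \nu(s,t):=\bigl(s^{\ell+j}\,t^{\ell-j}\bigr)_{-\ell\leqslant j\leqslant\ell}
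    \qquad\text{for $(s,t)\in\CC^2$.}
  \]
  This cone is irreducible and spans $\CC^{2\ell+1}$. It is stable under the
  conjugation, because
  $\tau\bigl(\nu(s,t)\bigr)=(-1)^{\ell}\,\nu(\overline{t},-\overline{s})$. At
  the point $\nu(s,t)$, the $(i,j)$-entry of $\bT$ factors as
  \[
    s^{\ell+j-i}\,t^{\ell-j+i}
    =\bigl(s^{2r-i}\,t^{i-1}\bigr)\bigl(s^{j-1}\,t^{2r-j}\bigr)\,.
  \]
  Therefore, both $\bT$ and $\bM$ have rank at most $1$ at every point of $\cX$.
\end{proof}

\begin{example}
  The form $f_1=c_0^2+|c_1|^2$ is a sum of squares. The next member of the
  family is the quartic in seven real variables
  \[
    f_2=\det\begin{bmatrix}
      c_0 & c_1 & c_2 & c_3\\
      -\overline{c_1} & c_0 & c_1 & c_2\\
      \overline{c_2} & -\overline{c_1} & c_0 & c_1\\
      -\overline{c_3} & \overline{c_2} & -\overline{c_1} & c_0
    \end{bmatrix}\,.
  \]
  It is not a sum of squares, but its product with $\Delta_1=c_0^2+|c_3|^2$ is a
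  sum of four squares. The sextic $f_3$ has a nonnegative multiplier of degree
  $4$, whereas its smallest sum-of-squares multiplier has degree $6$. For all
  $r\geqslant4$, the multiplier degree of $f_r$ exceeds its degree.
\end{example}

Let $\Delta_1,\Delta_2,\dotsc,\Delta_r$ be the leading principal minors of even
size of the matrix $\bM$ constructed in the proof of Theorem~\ref{t:cat}. They
are nonzero, because $\bM$ specializes to the identity matrix. For products of
these minors, the converse of Corollary~\ref{c:sos} holds.

\begin{theorem}
  \label{t:minors}
  Let $a_1,a_2,\dotsc,a_r$ be nonnegative integers and set
  $b_i:=a_i+a_{i+1}+\dotsb+a_r$. The product
  $\Delta_1^{a_1}\Delta_2^{a_2}\dotsb\Delta_r^{a_r}$ is a sum of squares if and
  only if no odd integer occurs twice in the sequence $b_1,b_2,\dotsc,b_r$.
\end{theorem}

\begin{proof}
  The form $\Delta_j$ has degree $2j$ and vanishes at every sum of $2j-1$ points
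  of $\cX$, so Lemma~\ref{l:secant} gives $\wt(\Delta_j)=2\omega_j$. Hence, the
  product has weight $2(b_1,b_2,\dotsc,b_r,0,\dotsc,0)$, and
  Corollary~\ref{c:sos} shows that the condition is necessary.

  For the converse, we induct on $a_1+a_2+\dotsb+a_r$. The empty product is a
  square, so let $j$ be the largest index with $a_j>0$. If $a_j\geqslant2$, then
  we remove the factor $\Delta_j^2$, which lowers each of $b_1,b_2,\dotsc,b_j$
  by $2$. If $a_j=1$, then $b_j=1$, so the hypothesis implies that either $j=1$
  or $a_{j-1}\geqslant1$. In this case, we remove the factor
  $\Delta_{j-1}\Delta_j$, which is a sum of squares by Lemma~\ref{l:jacobi}.
  This lowers each of $b_1,b_2,\dotsc,b_{j-1}$ by $2$ and replaces $b_j$ by $0$.
  In both cases, the new sequence has no repeated odd entry, so the remaining
  product is a sum of squares by induction.
\end{proof}

In particular, the product $\Delta_i\Delta_j$ is a sum of squares if and only if
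$|i-j|\leqslant1$, so the chain of transfers cannot skip a step. We finish by
showing that the lower bound on multipliers does not depend on the presence of
real zeros or on a determinantal representation.

\begin{corollary}
  \label{c:open}
  Fix integers $n\geqslant3$ and $d\geqslant1$, and set
  $r:=\min\bigl\{d,\lfloor(n+1)/4\rfloor\bigr\}$. There is a nonempty Euclidean
  open set of positive definite forms of degree $2d$ in $n$ variables, each of
  which has multiplier degree at least $r(r-1)$.
\end{corollary}

\begin{proof}
  Regard $F:=c_0^{2(d-r)}f_r$ as a form in $n\geqslant4r-1$ variables. Suppose
  that $g$ and $Fg$ are nonzero sums of squares. When a sum of squares is
  divisible by $c_0^2$, each polynomial being squared vanishes on the real
  hyperplane $c_0=0$ and is divisible by $c_0$. Cancelling repeatedly, we see
  that $f_r\,g$ is a sum of squares. Substitute real numbers for the extra
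  variables in such a way that $g$ remains nonzero. Theorem~\ref{t:cat} then
  gives $\deg g\geqslant r(r-1)$, so $\mdeg(F)\geqslant r(r-1)$.

  For any nonnegative integer $e$, let $C_e$ be the set of forms $G$ of degree
  $2d$ for which there is a nonzero homogeneous sum of squares $g$ of degree
  $2e$ such that $Gg$ is a sum of squares. The cone of sums of squares of any
  fixed degree is closed, and $g$ may be scaled to lie on the unit sphere, so
  $C_e$ is closed. Passing to terms of top degree shows that any form of degree
  $2d$ and multiplier degree $2e$ lies in $C_e$. The complement of the finitely
  many sets $C_e$ with $2e<r(r-1)$ is therefore an open neighbourhood of $F$ in
  which every nonzero nonnegative form has multiplier degree at least $r(r-1)$.
  Since $F$ is nonnegative, this neighbourhood meets the open cone of positive
  definite forms.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
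\end{document}
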